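\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\def\bR{\mathbb{R}}
\def\bC{\mathbb{C}}
\def\bS{\mathbb{S}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\arcosh}{arcosh}
\numberwithin{equation}{section}

\title[A Faber--Krahn inequality for band-limited functions]{A Faber--Krahn inequality for band-limited functions on $\bR^d$ and on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how large a band-limited function can be on a set of prescribed measure if its modulus is at most $1$ outside that set. In $\bR^d$, for every dimension, every volume and every $0<q<\infty$, the sets allowing the largest $L^q$ norm are exactly the balls. For polynomials on $\bS^2$, in every degree and for every area, they are exactly the caps. This gives the sharp Remez inequality on the sphere. We also show that caps minimise the energy leakage in the spherical Slepian problem up to an absolute constant, uniformly in the degree and the area.

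The proofs rest on a pointwise bound in terms of a critical Riesz potential of the set, which is attained at all points of a ball simultaneously. We obtain it by averaging over the fibres of rational maps and, on the sphere, by a sweeping argument with a rotating line.
\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to identify the sets on which band-limited functions of several variables concentrate best.

For analytic functions, questions of this kind are now well understood. Nicola and Tilli \cite{NT} proved that balls are the optimal sets for the short-time Fourier transform with Gaussian window. Ramos and Tilli \cite{RT} showed that pseudohyperbolic discs are optimal for the wavelet transform with Cauchy windows; see also Kulikov \cite{Kulikov}. Frank \cite{Frank} treated holomorphic polynomials on the Riemann sphere, and Kalaj \cite{Kalaj} the Bergman spaces of the ball. All these arguments start from a lower bound for the Laplacian of the logarithm of the energy density.

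No such bound is available for a band-limited function, whose zero set may be a hypersurface. For this reason the oldest question of the family, the conjecture of Donoho and Stark \cite{DS} on the real line, was settled only recently, by Abreu and Speckbacher \cite{AS}; see Zelent \cite{Zelent} for stability. Their proof moves the zeros of a trigonometric polynomial, and so depends on having a single variable. In several variables the theory of Slepian \cite{Slepian}, and its spherical version \cite{SDW}, find the best function once the set is given.

There are two classical ways of asking a function to be small outside a set $E$: by its energy there, as in Slepian's theory, or by its amplitude, as in the theory of Chebyshev and Dolph \cite{Dolph}. We solve the shape optimisation problem for the second one. The \emph{spectrum} of $f\in L^\infty(\bR^d)$ is the support of its Fourier transform, normalised so that $e^{ix\cdot\xi}$ has spectrum $\{\xi\}$. Call $\Phi:[0,\infty)\to[0,\infty)$ \emph{admissible} if it is nondecreasing and $s\mapsto\Phi(e^s)$ is convex. The main examples are $\Phi(t)=t^q$, $q>0$.

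\begin{theorem}\label{thm:euclid}
Let $d\ge1$, let $E\subset\bR^d$ have finite positive measure, and let $E^*=\{|x|<R\}$ have the same measure. Let $f\in L^\infty(\bR^d)$ have spectrum in the unit ball or, more generally, in a compact convex set of mean width at most $2$. If $|f|\le1$ almost everywhere outside $E$, then for every admissible $\Phi$
\begin{equation}\label{eq:euclid}
\int_E\Phi(|f|)\,dx\le\int_{E^*}\Phi(f_R)\,dx,\qquad f_R(x):=\cosh\sqrt{R^2-|x|^2}.
\end{equation}
If $\Phi$ is strictly increasing, equality holds if and only if, after a translation, $E=E^*$ up to a null set and $|f|=|f_R|$.
\end{theorem}

The function $f_R$ satisfies the hypotheses with $E=E^*$, so \eqref{eq:euclid} is sharp. Since only the mean width of the spectrum is prescribed, the theorem optimises the spatial set and the frequency set together.

Now let $\sigma$ be the normalised area on $\bS^2$, and let $\Pi_n$ be the space of complex polynomials of degree at most $n$ restricted to $\bS^2$, that is, the span of the spherical harmonics of degree at most $n$. We write $T_n$ for the Chebyshev polynomial.

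\begin{theorem}\label{thm:sphere}
Let $n\ge1$, let $E\subset\bS^2$ have area $\sigma(E)=m\in(0,1)$, and let $E^*=\{x_3>1-2m\}$ be the cap of the same area. If $f\in\Pi_n$ and $|f|\le1$ almost everywhere outside $E$, then for every admissible $\Phi$
\begin{equation}\label{eq:sphere}
\int_E\Phi(|f|)\,d\sigma\le\int_{E^*}\Phi(f_{n,m})\,d\sigma,\qquad f_{n,m}(x):=T_n\Big(\frac{x_3+m}{1-m}\Big).
\end{equation}
If $\Phi$ is strictly increasing, equality holds if and only if, after a rotation, $E=E^*$ up to a null set and $|f|=|f_{n,m}|$. Moreover,
\begin{equation}\label{eq:remez}
\max_{\bS^2}|f|\le T_n\Big(\frac{1+m}{1-m}\Big).
\end{equation}
\end{theorem}

Inequality \eqref{eq:remez} is the sharp Remez inequality on $\bS^2$. Its counterparts are due to Remez \cite{Remez} on an interval, to Brudnyi and Ganzburg \cite{BG} on convex bodies, and to Tikhonov and Yuditskii \cite{TY} on the circle. We are not aware of an earlier sharp version on the sphere. The dimension matters here: on $\bS^d$ with $d\ge3$, large caps are not optimal (Section~\ref{sec:higher}).

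The same method applies when the energy outside $E$ is measured. Put
\[
\lambda_n(E):=\max\Big\{\int_E|f|^2\,d\sigma\colon f\in\Pi_n,\ \int_{\bS^2}|f|^2\,d\sigma=1\Big\}.
\]

\begin{theorem}\label{thm:energy}
There is an absolute constant $C$ such that, for all $n\ge1$ and all $E\subset\bS^2$ of area $m\in(0,1)$,
\[
13\,\big(1-\lambda_n(E)\big)\ \ge\ (1+n\sqrt m)\Big(\frac{1-\sqrt m}{1+\sqrt m}\Big)^{2n+1}\ \ge\ \frac1C\,\big(1-\lambda_n(E^*)\big).
\]
\end{theorem}

Thus the least possible leakage, which is exponentially small in $n\sqrt m$, is achieved by caps up to an absolute factor. Earlier bounds for $\lambda_n(E)$, such as the large sieve estimates of \cite{SH}, are in terms of the local density of $E$. We do not prove the exact inequality $\lambda_n(E)\le\lambda_n(E^*)$.

Let us describe the proofs. Restricting $f$ to a single well-chosen line, as in \cite{BG}, is enough to bound $\max|f|$ in $\bR^d$, but not an integral of $|f|$. We instead bound $|f(y)|$ at every point $y$ by a function of one potential $u_E(y)$, in such a way that for a ball the same function attains the bound at every point. The Riesz rearrangement inequality then does the work which the isoperimetric inequality does in \cite{NT,RT}. The function $e^{u_E}$ is a form of the exponential transform studied by Gustafsson and Putinar \cite{GP}.

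On each line, the pointwise bound comes from averaging $f$ over the fibres of a rational map built from the set. This adapts the idea behind Boole's identity and the Aleksandrov operator (see \cite{CMR}), and the maps are related to Pommerenke's formula for the Ahlfors function of a linear set \cite{Pommerenke}. On the sphere, the average is a polynomial provided each circle is weighted about a median of its own. We arrange this by letting a line rotate about a moving pivot, a continuous version of the windmill process of combinatorial geometry.

Section 2 introduces the potential and the two averaging lemmas. Section 3 contains the pointwise inequality and the proofs of Theorems \ref{thm:euclid} and \ref{thm:sphere}. Section 4 treats the energy problem and spheres of higher dimension.

\section{Notation and one-dimensional reductions}

We write $\mu$ for Lebesgue measure on $\bR^d$ or for $\sigma$ on $\bS^2$. For a set $A$, we denote by $A^*$ the ball of the same measure centred at the origin or at the north pole $e$. On the sphere we use
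\[
\delta(x,y)=\tfrac14|x-y|^2=\tfrac12(1-x\cdot y),\qquad B(y,\rho)=\{x\colon\delta(x,y)<\rho\}.
\]
For fixed $y$, the function $\delta(\cdot,y)$ is uniformly distributed on $[0,1]$ under $\sigma$. In $\bR^d$, $B(y,\rho)$ is the Euclidean ball.

\subsection{The potential of a set}
For $E\subset\bR^d$ of finite measure define
\begin{equation}\label{eq:u-euclid}
u_E(y)=\frac2{|\bS^{d-1}|}\Big(\int_{E\setminus B(y,1)}\frac{dx}{|x-y|^d}-\int_{B(y,1)\setminus E}\frac{dx}{|x-y|^d}\Big)\in[-\infty,\infty),
\end{equation}
where $|\bS^0|=2$. This is increasing in $E$. For $A\subset\bR$ we put $h(A)=e^{u_A(0)}$, so that $h((-a,b))=ab$ for $a,b>0$. In polar coordinates,
\begin{equation}\label{eq:polar}
u_E(y)=\frac1{|\bS^{d-1}|}\int_{\bS^{d-1}}\log h\big(\{r\in\bR\colon y+r\theta\in E\}\big)\,d\theta.
\end{equation}
The intersecting chords theorem therefore gives, for the ball of radius $R$,
\begin{equation}\label{eq:u-ball}
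u_{E^*}(y)=\log(R^2-|y|^2),\qquad y\in E^*.
\end{equation}

For $E\subset\bS^2$ and $0<L\le\infty$ define
\begin{equation}\label{eq:u-sphere}
u^L_E(y)=-\int_{\bS^2\setminus E}\min\Big(\frac1{\delta(x,y)},L\Big)\,d\sigma(x),\qquad u_E=u_E^\infty.
\end{equation}
If $\delta(y,e)=s$, the mean of $1/\delta(\cdot,y)$ over the parallel $\{\delta(\cdot,e)=s'\}$ is $1/|s-s'|$. Hence, for the cap of area $m$ and $s<m$,
\begin{equation}\label{eq:u-cap}
u_{E^*}(y)=\log\frac{m-s}{1-s},\qquad \coth\frac{|u_{E^*}(y)|}2=\frac{1+m-2s}{1-m}=\frac{y_3+m}{1-m}.
\end{equation}

We shall use the Riesz rearrangement inequality in the following form. Let $A,E$ have finite positive measure, less than $1$ in the case of the sphere, and let $K\ge0$ be bounded and nonincreasing. Then
\begin{equation}\label{eq:riesz}
\int_A\int_EK(|x-y|)\,d\mu(x)\,d\mu(y)\le\int_{A^*}\int_{E^*}K(|x-y|)\,d\mu(x)\,d\mu(y).
\end{equation}
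If $K$ is strictly decreasing, equality forces $A$ and $E$ to be concentric balls up to null sets. See \cite[Theorems 3.7 and 3.9]{LL} for $\bR^d$, and \cite{BT,BH} for the sphere.

\begin{lemma}\label{lem:rearr}
Let $E$ be as in Theorem \ref{thm:euclid} or \ref{thm:sphere}. Then $u_E\le M:=\max u_{E^*}$. If $\psi$ is convex, nondecreasing and bounded below on an open half-line containing $(-\infty,M]$, then
\begin{equation}\label{eq:rearr}
\int_E\psi(u_E)\,d\mu\le\int_{E^*}\psi(u_{E^*})\,d\mu.
\end{equation}
If $\psi$ is strictly increasing, equality implies that $E$ is a ball up to a null set. The two inequalities also hold with $u^L$ in place of $u$.
\end{lemma}

\begin{proof}
By Tonelli's theorem, each of our potentials has the form
\begin{equation}\label{eq:layer}
u_E(y)=\int_0^\infty\big(\mu(E\cap B(y,\rho))-v(\rho)\big)\,w(\rho)\,d\rho,
\end{equation}
with $v,w\ge0$ independent of $E$ and $y$. In $\bR^d$ we have $v(\rho)=|B(0,\min(\rho,1))|$ and $w(\rho)=2/(\rho|B(0,\rho)|)$. On the sphere, $v(\rho)=\min(\rho,1)$ and $w(\rho)=\rho^{-2}1_{\{\rho>1/L\}}$. The positive part of the integrand has an integrable majorant independent of $y$. The integrand is largest when $E$ is a ball centred at $y$, which proves $u_E\le M$.

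Fix $t<M$ and let $A=\{y\in E\colon u_E(y)>t\}$. Since $u_{E^*}$ is integrable on $E^*$,
\[
\int_{A^*}u_{E^*}\,d\mu-\int_Au_E\,d\mu=\int_0^\infty\mathcal D(\rho)\,w(\rho)\,d\rho,
\]
where
\[
\mathcal D(\rho)=\int_{A^*}\mu(E^*\cap B(y,\rho))\,d\mu(y)-\int_A\mu(E\cap B(y,\rho))\,d\mu(y)
\]
is nonnegative by \eqref{eq:riesz}. Consequently
\begin{equation}\label{eq:hinge}
\int_E(u_E-t)_+\,d\mu\le\int_{A^*}(u_{E^*}-t)\,d\mu\le\int_{E^*}(u_{E^*}-t)_+\,d\mu.
\end{equation}
As $\psi(u)=\psi(-\infty)+\int_{(-\infty,M)}(u-t)_+\,d\psi'(t)$ for $u\le M$, we get \eqref{eq:rearr}.

If $\psi$ is strictly increasing, the measure $d\psi'$ charges $(-\infty,M)$. Equality in \eqref{eq:rearr} then gives equality in \eqref{eq:hinge} for some $t<M$. For this $t$ we have $\mu(A)>0$, and $\mathcal D=0$ almost everywhere because $w>0$. Integrating $\mathcal D$ against $e^{-\rho}$ gives equality in \eqref{eq:riesz} for a strictly decreasing kernel. Hence $E$ is a ball.
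\end{proof}

\subsection{Averaging on the line}
We recall the inequality of Duffin and Schaeffer \cite[Theorem 6.2.6]{Boas}: an entire function $G$ of exponential type at most $\tau$, which is real and bounded by $1$ in modulus on $\bR$, satisfies $|G(iy)|\le\cosh\tau y$ for real $y$.

\begin{lemma}\label{lem:line}
Let $F$ be entire with $|F(z)|\le C_0e^{\tau|\operatorname{Im}z|}$. Let $A\ni0$ be a finite union of bounded open intervals with disjoint closures, and suppose that $|F|\le1$ on $\bR\setminus A$. Then
\[
|F(0)|\le\cosh\big(\tau\sqrt{h(A)}\big).
\]
\end{lemma}

\begin{proof}
After multiplying $F$ by a unimodular constant and replacing it by $\frac12(F(z)+\overline{F(\bar z)})$, we may assume that $F$ is real on $\bR$. Let $(b_-,b_+)$ be the component of $A$ containing $0$. Let the other $p$ components have endpoints $a_j,b_j$ with $|a_j|<|b_j|$. Put
\[
\varphi(z)=(z-b_-)(z-b_+)\prod_{j=1}^p\frac{z-b_j}{z-a_j}.
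\]
By \eqref{eq:u-euclid} with $d=1$, we have $\varphi(0)=-h$, where $h=h(A)$.

The set $\bR\setminus\overline A$ has $p+2$ components. On each of them $\varphi$ is positive, tends to $0$ at the end nearer to the origin, and tends to $+\infty$ at the other end. Since $\varphi$ has degree $p+2$, each $s>0$ has exactly one preimage $r_l=r_l(s)$ in each component and no other preimage in $\bC$. These preimages are simple, and $r_l\varphi'(r_l)>0$. Define
\[
k(s)=\sum_l\pi_lF(r_l),\qquad \pi_l=\frac{s+h}{r_l\varphi'(r_l)}>0.
\]

Choose $C>0$ so that $|\varphi(z)-z^2|\le C|z|$ for $|z|\ge C$. For every $s\in\bC$ and $|z|\ge\sqrt{|s|}+2C$ we then have $|\varphi(z)-s|\ge2C^2$. The residue theorem gives, for $s>0$,
\begin{equation}\label{eq:contour}
k(s)=F(0)+\frac{s+h}{2\pi i}\oint_{|z|=\varrho}\frac{F(z)\,dz}{z(\varphi(z)-s)},\qquad\varrho\ge\sqrt{|s|}+2C.
\end{equation}
Taking $F=1$ and letting $\varrho\to\infty$ shows that $\sum_l\pi_l=1$. Hence $|k|\le1$ on $(0,\infty)$.

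Formula \eqref{eq:contour} also extends $k$ to an entire function with $k(-h)=F(0)$ and $|k(s)|\le C'(1+|s|)e^{\tau\sqrt{|s|}}$. It remains to apply the Duffin--Schaeffer inequality to $G(z)=k(z^2)$ at $z=i\sqrt h$.
\end{proof}

\subsection{Averaging on the circle}
In a rational parameter, a trigonometric polynomial of degree at most $n$ has the form
\begin{equation}\label{eq:trig}
F(r)=\frac{P(r)}{(1+r^2)^n},\qquad\deg P\le2n.
\end{equation}

\begin{lemma}\label{lem:circle}
Let $F$ be as in \eqref{eq:trig}, and let $D\subset\bR$ be a nonempty finite union of disjoint nondegenerate compact intervals. Choose $c\in\bR$ and define $m\in(0,1)$ by
\[
\int_D\frac{\sgn(r-c)}{1+r^2}\,dr=0,\qquad\log\frac1m=\int_D\frac{|r-c|}{1+r^2}\,dr.
\]
Then there are probability measures $\pi_s$ on $D$, for $m<s<1$, such that
\begin{equation}\label{eq:disint}
\int_Dg(r)\frac{|r-c|}{1+r^2}\,dr=\int_m^1\Big(\int g\,d\pi_s\Big)\frac{ds}s\qquad\text{for all }g\in C(D),
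\end{equation}
and such that $k(s)=\int F\,d\pi_s$ is a polynomial of degree at most $n$ with $k(0)=F(\infty)$.
\end{lemma}

\begin{proof}
Cut $D$ at $c$ if necessary, so that it consists of intervals $I_1,\dots,I_p$, each lying on one side of $c$. Let $a_j$ be the endpoint of $I_j$ nearer to $c$, and $b_j$ the other one. Put
\[
S(z)=\prod_{j=1}^p\frac{z-b_j}{z-a_j}=\exp\int_D\frac{\sgn(r-c)}{r-z}\,dr,\qquad \varphi=\frac{m(1-S)}{1-mS}.
\]
We have $S(\infty)=1$, and the choice of $c$ and $m$ gives $S(i)=S(-i)=1/m$. So $\varphi$ is a rational function of degree $p$ which vanishes at $\infty$ and has poles at $\pm i$.

Inside $I_j$ the function $S$ is negative, with a zero at $b_j$ and a pole at $a_j$. Thus $\varphi$ runs from $m$ at $b_j$ to $1$ at $a_j$. By the degree count, each $s\in(m,1)$ has one simple preimage $r_j=r_j(s)$ in each $I_j$ and no others, and $(r_j-c)\varphi'(r_j)<0$. Let $\pi_s$ give to the point $r_j$ the positive mass
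\[
-\frac{s\,(r_j-c)}{(1+r_j^2)\,\varphi'(r_j)}.
\]
The substitution $s=\varphi(r)$ on each $I_j$ proves \eqref{eq:disint}.

The number $k(s)$ is the sum of the residues at the points $r_j$ of the rational differential
\[
\frac{s}{s-\varphi(z)}\,F(z)\,\frac{z-c}{1+z^2}\,dz.
\]
Its only other possible poles are $\infty$ and $\pm i$. The residue at $\infty$ is $-F(\infty)$. Near $\pm i$ we expand $s/(s-\varphi)=-\sum_{l\ge1}s^l\varphi^{-l}$. There $\varphi^{-l}$ vanishes to order at least $l$, while the remaining factors have a pole of order at most $n+1$. So only the terms with $1\le l\le n$ contribute. Since all the residues add up to zero,
\[
k(s)=F(\infty)+\gamma_1s+\dots+\gamma_ns^n
\]
for some constants $\gamma_l$. The case $F=1$, $n=0$ shows that $\pi_s$ has total mass $1$.
\end{proof}

\section{The main inequality}

\subsection{Reduction to a pointwise estimate}
Theorems \ref{thm:euclid} and \ref{thm:sphere} will follow from a more precise statement, which takes the geometry of $E$ into account.

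\begin{theorem}\label{thm:pointwise}
Under the hypotheses of Theorem \ref{thm:euclid},
\begin{equation}\label{eq:point-euclid}
|f(y)|\le\cosh\big(e^{u_E(y)/2}\big)\qquad\text{for all }y\in\bR^d.
\end{equation}
Under the hypotheses of Theorem \ref{thm:sphere},
\begin{equation}\label{eq:point-sphere}
|f(y)|\le T_n\Big(\coth\frac{|u_E(y)|}2\Big)\qquad\text{for all }y\in\bS^2.
\end{equation}
The right-hand sides are read as $1$ when $u_E(y)=-\infty$.
\end{theorem}

By \eqref{eq:u-ball} and \eqref{eq:u-cap}, when $E=E^*$ the functions $f_R$ and $f_{n,m}$ give equality at every point of $E^*$. Note that $f_R$ does have spectrum in the unit ball. This follows from the Paley--Wiener--Schwartz theorem and the bound $|\operatorname{Im}\sqrt{z\cdot z-R^2}|\le|\operatorname{Im}z|+R$ for $z\in\bC^d$.

\begin{proof}[Proof of Theorems \ref{thm:euclid} and \ref{thm:sphere}]
For $\nu>0$ let
\begin{equation}\label{eq:b}
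b(\nu)=\log\coth\frac\nu4,\qquad\text{so that}\qquad\cosh b(\nu)=\coth\frac\nu2.
\end{equation}
Since $b'(\nu)=-1/(2\sinh(\nu/2))$, the function $b$ is positive, convex and strictly decreasing. Put $\psi(u)=\Phi(\cosh e^{u/2})$ in the Euclidean case, and $\psi(u)=\Phi(\cosh(nb(-u)))$, $u<0$, on the sphere. As $\log\cosh$ is convex and increasing on $[0,\infty)$ and $\Phi$ is admissible, $\psi$ is convex and nondecreasing. Theorem \ref{thm:pointwise} and Lemma \ref{lem:rearr} give
\[
\int_E\Phi(|f|)\,d\mu\le\int_E\psi(u_E)\,d\mu\le\int_{E^*}\psi(u_{E^*})\,d\mu.
\]
By \eqref{eq:u-ball} and \eqref{eq:u-cap}, this is \eqref{eq:euclid} or \eqref{eq:sphere}. On the sphere Lemma \ref{lem:rearr} also gives $u_E\le\log m$, and then \eqref{eq:point-sphere} yields \eqref{eq:remez}.

Suppose that $\Phi$ is strictly increasing and that equality holds. By Lemma \ref{lem:rearr}, $E$ is a ball, which we may take to be $E^*$. Equality in the first step then says that $|f|$ equals $f_R$, or $f_{n,m}$, almost everywhere on $E^*$. As $|f|^2$ is real analytic, the two moduli agree everywhere. The converse is clear.
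\end{proof}

\subsection{The Euclidean estimate}

\begin{proof}[Proof of \eqref{eq:point-euclid}]
We may assume that $|f(y)|>1$. Since $u_E$ increases with $E$, we may also assume that $E=\{|f|>1\}$.

Let $2\tau(\theta)$ be the width, in the direction $\theta$, of the convex set containing the spectrum. By hypothesis the mean of $\tau$ is at most $1$. The Paley--Wiener--Schwartz and Phragm\'en--Lindel\"of theorems show that, for a suitable real $\xi$, the entire function $F(z)=e^{-i\xi z}f(y+z\theta)$ satisfies
\[
|F(z)|\le\|f\|_\infty\,e^{\tau(\theta)|\operatorname{Im}z|}.
\]

For almost every $\theta$ the set $A_\theta=\{r\in\bR\colon|F(r)|>1\}$ has finite measure. Fix such a $\theta$ and $1<t<|f(y)|$. Since $F$ is Lipschitz on $\bR$, the set $\{|F|>t\}$ is bounded, and by analyticity it has finitely many components. Merge those which share an endpoint and apply Lemma \ref{lem:line} to $F/t$. Using the monotonicity of $h$ and letting $t\to1$, we obtain
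\[
0<\arcosh|f(y)|\le\tau(\theta)\sqrt{h(A_\theta)}.
\]
Now take logarithms and average over $\theta$. The mean of $\log\tau$ is at most $0$ by Jensen's inequality. So \eqref{eq:polar} gives $\log\arcosh|f(y)|\le u_E(y)/2$.
\end{proof}

\subsection{The spherical estimate}
Stereographic projection from $y$ turns the circles through $y$ into lines. Polar coordinates would give each line through the origin the weight $|r|$. Lemma \ref{lem:circle}, however, needs the weight $|r-c|$, with $c$ depending on the line. The next lemma allows this. On each line, $r$ denotes an arclength parameter.

\begin{lemma}\label{lem:windmill}
Let $W\ge0$ be continuous and compactly supported in $\bR^2$. If
\[
\inf_{c\in\bR}\int_\ell W\,|r-c|\,dr\le\Lambda
\]
for every line $\ell$, then $\int_{\bR^2}W\le\pi\Lambda$.
\end{lemma}

\begin{proof}
Put $e_\theta=(\cos\theta,\sin\theta)$, $e_\theta^\perp=(-\sin\theta,\cos\theta)$ and
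\[
J(\theta,p,c)=\int_\bR W(pe_\theta^\perp+re_\theta)\,|r-c|\,dr.
\]
This function is continuous, and it is convex in $c$. If $W$ is supported in $B(0,L)$, its infimum over $c$ is attained in $[-L,L]$. Fix $\varepsilon>0$. Every point $(\theta,p)$ has a neighbourhood on which $J<\Lambda+\varepsilon$ for one fixed $c\in[-L,L]$. By convexity, a partition of unity produces a smooth function $c(\theta,p)$ with values in $[-L,L]$ such that
\[
J(\theta,p,c(\theta,p))<\Lambda+\varepsilon\qquad\text{for all }\theta,p.
\]

Consider the equation $p'(\theta)=-c(\theta,p(\theta))$. Its solutions exist on $[0,\pi]$, depend continuously on $p(0)$, and satisfy $|p(\pi)-p(0)|\le\pi L$. By the intermediate value theorem, one of them has $p(0)+p(\pi)=0$. For this solution the map
\[
[0,\pi]\times\bR\ni(\theta,r)\longmapsto p(\theta)e_\theta^\perp+re_\theta
\]
is onto $\bR^2$, because for each $z$ the function $z\cdot e_\theta^\perp-p(\theta)$ takes opposite values at $0$ and $\pi$. Its Jacobian has modulus $|r+p'(\theta)|=|r-c(\theta,p(\theta))|$. Since $W\ge0$, the area formula gives
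\[
\int_{\bR^2}W\le\int_0^\pi J\big(\theta,p(\theta),c(\theta,p(\theta))\big)\,d\theta\le\pi(\Lambda+\varepsilon).\qedhere
\]
\end{proof}

Together, Lemmas \ref{lem:circle} and \ref{lem:windmill} compare a spherical polynomial with polynomials of one variable.

\begin{proposition}\label{prop:compare}
Let $n\ge1$, $f\in\Pi_n$, $y\in\bS^2$ and $0<t<|f(y)|$. Let $g\ge0$ be continuous and nonincreasing on $[0,\infty)$, concave on $[0,t]$ and zero on $[t,\infty)$. Then
\begin{equation}\label{eq:compare}
\int_{\bS^2}\frac{g(|f(x)|)}{\delta(x,y)}\,d\sigma(x)\le\sup_{\nu,\,k}\int_{e^{-\nu}}^1g(|k(s)|)\,\frac{ds}s,
\end{equation}
where the supremum is over all $\nu>0$ and all polynomials $k$ of degree at most $n$ with $k(0)=f(y)$ and $|k|\le t$ on $[e^{-\nu},1]$.
\end{proposition}

\begin{proof}
Let $\Lambda\ge0$ be the supremum. In a stereographic coordinate $z\in\bR^2$ which sends $y$ to infinity,
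\[
\delta(x,y)=\frac1{1+|z|^2},\qquad d\sigma=\frac{dz}{\pi(1+|z|^2)^2},
\]
and $(1+|z|^2)^nf$ is a polynomial of degree at most $2n$. The left-hand side of \eqref{eq:compare} equals $\pi^{-1}\int W$, where $W=g(|f|)/(1+|z|^2)$. This function has compact support because $|f(y)|>t$. So it suffices to check the hypothesis of Lemma \ref{lem:windmill}.

Parametrise a line by $z=pe_\theta^\perp+\sqrt{1+p^2}\,re_\theta$. Along it, $f$ becomes a function $F(r)$ of the form \eqref{eq:trig} with $F(\infty)=f(y)$. The factors $1+p^2$ cancel, and the quantity to be bounded is
\[
\inf_c\int_\bR g(|F(r)|)\,\frac{|r-c|}{1+r^2}\,dr.
\]
Let $D$ be the compact set $\{|F|\le t\}$ with its isolated points removed. If $D$ is empty, the integral vanishes. Otherwise take $c$, $m$, $\pi_s$ and $k$ from Lemma \ref{lem:circle}. For $m<s<1$ we have $|k(s)|\le\int|F|\,d\pi_s\le t$. Hence $\int g(|F|)\,d\pi_s\le g(|k(s)|)$, by Jensen's inequality and the monotonicity of $g$. By \eqref{eq:disint}, the integral for this $c$ is at most $\int_m^1g(|k|)\,ds/s\le\Lambda$.
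\end{proof}

\begin{proof}[Proof of \eqref{eq:point-sphere}]
Assume that $|f(y)|>1$, and define $\nu_*>0$ by $|f(y)|=T_n(\coth(\nu_*/2))$. Let $(\nu,k)$ be as in Proposition \ref{prop:compare} with $t=1$. Chebyshev's extremal property on the interval $[e^{-\nu},1]$ gives $|k(0)|\le T_n(\coth(\nu/2))$, so $\nu\le\nu_*$.

Apply the proposition with $g(v)=\min(1,j(1-v)_+)$ and let $j\to\infty$. This gives
\[
\int_{\{|f|<1\}}\frac{d\sigma(x)}{\delta(x,y)}\le\nu_*.
\]
The polynomial $|f|^2$ is not constant on $\bS^2$, so $\{|f|=1\}$ is a null set. Thus $\bS^2\setminus E\subset\{|f|<1\}$ up to a null set, and $|u_E(y)|\le\nu_*$. This is \eqref{eq:point-sphere}, and the proof of Theorem \ref{thm:pointwise} is complete.
\end{proof}

\noindent\textbf{Remark.} The function $f_R$ is not square integrable, but \eqref{eq:euclid} remains sharp in the Paley--Wiener space. Take a Schwartz function $\chi$ with spectrum in the unit ball and $|\chi|\le\chi(0)=1$. Then $f_R((1-\varepsilon)x)\chi(\varepsilon x)$ is a Schwartz function with spectrum in the unit ball. It is bounded by $1$ outside the ball of radius $R/(1-\varepsilon)$, and tends to $f_R$ locally uniformly as $\varepsilon\to0$.

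\section{Other norms and related problems}

\subsection{A pointwise bound by the energy}
With a quadratic $g$ in Proposition \ref{prop:compare}, the Legendre polynomials $P_n$ take the place of $T_n$. For $n\ge1$ put
\[
\kappa(\nu)=\int_0^\nu P_n\Big(\coth\frac v2\Big)^{-2}\,dv.
\]
Its derivative is increasing and takes values in $(0,1)$, so $\kappa$ is convex.

\begin{proposition}\label{prop:energy}
Let $f\in\Pi_n$ and $y\in\bS^2$. Let $0\le\eta\le1$ be a measurable function on $\bS^2$ for which $\nu_0=\int\eta\,d\sigma/\delta(\cdot,y)$ is finite and positive. Then
\begin{equation}\label{eq:point-energy}
\int_{\bS^2}\frac{|f(x)|^2\,\eta(x)}{\delta(x,y)}\,d\sigma(x)\ \ge\ \kappa(\nu_0)\,|f(y)|^2\ \ge\ e^{-(2n+1)b(\nu_0)}\,|f(y)|^2.
\end{equation}
\end{proposition}

\begin{proof}
We may assume that $f(y)=1$. We first claim that
\begin{equation}\label{eq:legendre}
\int_{e^{-\nu}}^1|k(s)|^2\,\frac{ds}s\ge\kappa(\nu)\qquad\text{whenever }\deg k\le n,\ k(0)=1.
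\end{equation}
Let $\zeta(s)=(1+e^{-\nu}-2s)/(1-e^{-\nu})$, $z=\zeta(0)=\coth(\nu/2)$ and $k_0=P_n(\zeta)/P_n(z)$. On $[e^{-\nu},1]$, the polynomial $k_0$ is orthogonal in $L^2(ds/s)$ to every polynomial of degree at most $n$ vanishing at $0$. So it minimises the left-hand side, and the minimum is
\[
\int_{e^{-\nu}}^1k_0\,\frac{ds}s=\frac1{P_n(z)}\int_{-1}^1\frac{P_n(\zeta)}{z-\zeta}\,d\zeta=\frac{2Q_n(z)}{P_n(z)},
\]
where $Q_n$ is the Legendre function of the second kind. The Wronskian relation $(Q_n/P_n)'=-1/((z^2-1)P_n^2)$, together with $dz/d\nu=-(z^2-1)/2$, identifies this value with $\kappa(\nu)$. This proves \eqref{eq:legendre}.

Now take $t^2=\kappa'(\nu_0)<1$ and $g(v)=(t^2-v^2)_+$ in Proposition \ref{prop:compare}. By \eqref{eq:legendre} and convexity,
\[
\int_{\bS^2}\frac{(t^2-|f|^2)\,\eta}{\delta(\cdot,y)}\,d\sigma\le\sup_{\nu>0}\big(t^2\nu-\kappa(\nu)\big)=t^2\nu_0-\kappa(\nu_0).
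\]
This is the first inequality in \eqref{eq:point-energy}.

For the second, write Laplace's formula as
\begin{equation}\label{eq:laplace}
P_n(\cosh\beta)=\frac{e^{n\beta}}\pi\int_0^\pi\Big(1-q\sin^2\frac\phi2\Big)^n\,d\phi,\qquad q=1-e^{-2\beta}.
\end{equation}
The integrand is at most $e^{-nq\phi^2/\pi^2}$, and $\sinh\beta=qe^\beta/2$. Therefore
\[
\sinh\beta\;P_n(\cosh\beta)^2\le\frac\pi{8n}\,e^{(2n+1)\beta}.
\]
The substitution $\beta=b(v)$ now gives
\[
\kappa(\nu_0)=\int_{b(\nu_0)}^\infty\frac{2\,d\beta}{\sinh\beta\;P_n(\cosh\beta)^2}\ge\frac{16n}{\pi(2n+1)}\,e^{-(2n+1)b(\nu_0)},
\]
and the constant exceeds $1$.
\end{proof}

\subsection{The spherical Slepian problem}

\begin{proof}[Proof of Theorem \ref{thm:energy}]
For $0\le s<m$ let
\[
a(s)=\arcosh\frac{1+m-2s}{1-m},\qquad\text{so that}\qquad a'(s)=-\frac1{\sqrt{(m-s)(1-s)}}.
\]
Put $a_0=a(0)=\log\frac{1+\sqrt m}{1-\sqrt m}$ and $X=e^{(2n+1)a_0}$. The middle term in the theorem is $(1+n\sqrt m)/X$.

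\emph{Arbitrary sets.} Let $f\in\Pi_n$, $\mathcal T=\int_{\bS^2\setminus E}|f|^2\,d\sigma$ and $L=4/m$. Proposition \ref{prop:energy} with $\eta=1_{\bS^2\setminus E}\min(1,L\delta(\cdot,y))$ gives
\begin{equation}\label{eq:truncated}
|f(y)|^2\le\frac{4\mathcal T}m\,\psi(u_E^L(y)),\qquad\psi(u)=e^{(2n+1)b(-u)}.
\end{equation}
The function $\psi$ is convex and increasing on $(-\infty,0)$. By Lemma \ref{lem:rearr},
\[
\int_E|f|^2\,d\sigma\le\frac{4\mathcal T}m\int_{E^*}\psi(u^L_{E^*})\,d\sigma.
\]

By \eqref{eq:layer}, $u^L_{E^*}(y)$ is a nonincreasing function of $s=\delta(y,e)$. If $s\le m/4$, the triangle inequality for $\sqrt\delta$ shows that $\delta(\cdot,y)\ge m/4$ outside $E^*$. The truncation is then inactive, and $\psi(u^L_{E^*}(y))=e^{(2n+1)a(s)}$ by \eqref{eq:u-cap}. Since $a'\le-1/\sqrt m$,
\[
\int_{E^*}\psi(u^L_{E^*})\,d\sigma\le4\int_0^{m/4}e^{(2n+1)a(s)}\,ds\le4X\min\Big(\frac m4,\frac{\sqrt m}{2n}\Big).
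\]
Thus $\int_E|f|^2\,d\sigma\le X\mathcal T\min(4,8/(n\sqrt m))$, which implies
\[
(1+n\sqrt m)\int_E|f|^2\,d\sigma\le12X\mathcal T.
\]
Also $1+n\sqrt m\le X$, because $a_0\ge2\sqrt m$. Adding the two contributions gives $(1+n\sqrt m)\int_{\bS^2}|f|^2\,d\sigma\le13X\mathcal T$, which is the first inequality.

\emph{Caps.} Below, $c$ and $C$ denote positive absolute constants. For $m\le1/4$ we have $a_0\le\frac83\sqrt m$. So if $n\sqrt m<1/2$, then $X\le e^4$ and there is nothing to prove. Assume that $n\sqrt m\ge1/2$, and test with $f=k(\delta(\cdot,e))$, where
\[
k(s)=\sum_{j=0}^n(2j+1)\,P_j(\cosh a_0)\,P_j\Big(\frac{1+m-2s}{1-m}\Big).
\]
By orthogonality, $\int_m^1k^2\,ds=(1-m)k(0)$.

For $0\le s\le\sqrt m/(4n)$ we have $s\le m/2$, and hence $a_0-a(s)\le1/(2n)$. By \eqref{eq:laplace}, $e^{-j\beta}P_j(\cosh\beta)$ is nonincreasing in $\beta$. It follows that $k(s)\ge e^{-1/2}k(0)$ for these $s$, and so
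\begin{equation}\label{eq:test}
1-\lambda_n(E^*)\le\frac{C\,n(1-m)}{\sqrt m\,k(0)}.
\end{equation}

It remains to bound $k(0)$ from below. For $\beta=a_0$ we have $q\le4\sqrt m$ in \eqref{eq:laplace}. Keeping only the range $\phi\le(1+jq)^{-1/2}$ gives
\[
P_j(\cosh a_0)^2\ge\frac{c\,e^{2ja_0}}{1+4j\sqrt m}.
\]
There are at least $1/(4\sqrt m)$ integers $j$ with $0\le n-j\le1/(4\sqrt m)$. Each of them satisfies $j\sqrt m\ge1/4$ and $(n-j)a_0\le2/3$; if $m>1/4$, the only one is $j=n$. So each contributes at least $c\,e^{2na_0}/\sqrt m$ to $k(0)$, and $k(0)\ge c\,e^{2na_0}/m$. Since $(1-m)e^{a_0}\le4$, \eqref{eq:test} becomes $1-\lambda_n(E^*)\le Cn\sqrt m/X$.
\end{proof}

The proof also shows that any set which does at least as well as the cap is close to a cap.

\begin{corollary}
Fix $m\in(0,1)$. If $n\ge2$, $\sigma(E)=m$ and $\lambda_n(E)\ge\lambda_n(E^*)$, then there is $y\in\bS^2$ with
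\[
\sigma\big(E\,\triangle\,B(y,m)\big)\le C_m\sqrt{\frac{\log n}n}.
\]
\end{corollary}

\begin{proof}
We may assume that $n$ is large in terms of $m$. Let $y$ maximise the continuous function $u_E^L$, where $L=4/m$, and put $\nu=-u_E^L(y)$. By Theorem \ref{thm:energy} and \eqref{eq:truncated},
\[
\frac X{C(n+1)}\le\frac1{1-\lambda_n(E)}\le5\,e^{(2n+1)b(\nu)}.
\]
Since $a_0=b(\log(1/m))$, this gives $\nu-\log(1/m)\le C_m(\log n)/n$.

Let $v=\sigma(B(y,m)\setminus E)=\sigma(E\setminus B(y,m))$. The kernel in \eqref{eq:u-sphere} is at least $1/m$ on $B(y,m)$ and equals $1/\delta$ outside it. Therefore
\[
\nu-\log\frac1m\ge\frac vm-\int_m^{m+v}\frac{ds}s\ge c_mv^2.\qedhere
\]
\end{proof}

\subsection{Spheres of higher dimension}\label{sec:higher}
Theorem \ref{thm:sphere} does not extend to $\bS^d$ for $d\ge3$. Fix $n\ge1$ and let $E=\{|x_1|>\varepsilon\}$, whose complement has measure of order $\varepsilon$. The polynomial $T_n(x_1/\varepsilon)$ is bounded by $1$ outside $E$, and each of its $L^q(E)$ norms is of order $\varepsilon^{-n}$ as $\varepsilon\to0$.

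The complement of a cap with the same measure as $E$ is a cap of radius of order $\varepsilon^{1/d}$. A polynomial of degree $n$ bounded by $1$ there is $O(\varepsilon^{-2n/d})$ on the whole sphere. This follows by trigonometric interpolation at $2n+1$ equally spaced points of the small cap on each great circle through its centre. Since $2n/d<n$, caps are not optimal for small $\varepsilon$.

On $\bS^2$, we expect that the constants in Theorem \ref{thm:energy} can be removed, that is, $\lambda_n(E)\le\lambda_n(E^*)$ for every degree and every area. The argument above cannot give this, because the polynomials extremal for \eqref{eq:point-energy} are Legendre polynomials rather than Slepian functions.

\begin{thebibliography}{99}

\bibitem{AS} L.~D. Abreu and M. Speckbacher, \emph{Optimal concentration in the Paley--Wiener space}, arXiv:2607.19192.

\bibitem{BT} A. Baernstein II and B.~A. Taylor, \emph{Spherical rearrangements, subharmonic functions, and $*$-functions in $n$-space}, Duke Math. J. 43 (1976), 245--268.

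\bibitem{Boas} R.~P. Boas, \emph{Entire Functions}, Academic Press, 1954.

\bibitem{BG} Yu.~A. Brudnyi and M.~I. Ganzburg, \emph{On an extremal problem for polynomials in $n$ variables}, Math. USSR Izv. 7 (1973), 345--356.

\bibitem{BH} A. Burchard and H. Hajaiej, \emph{Rearrangement inequalities for functionals with monotone integrands}, J. Funct. Anal. 233 (2006), 561--582.

\bibitem{CMR} J.~A. Cima, A.~L. Matheson and W.~T. Ross, \emph{The Cauchy Transform}, American Mathematical Society, 2006.

\bibitem{Dolph} C.~L. Dolph, \emph{A current distribution for broadside arrays which optimizes the relationship between beam width and side-lobe level}, Proc. IRE 34 (1946), 335--348.

\bibitem{DS} D.~L. Donoho and P.~B. Stark, \emph{Uncertainty principles and signal recovery}, SIAM J. Appl. Math. 49 (1989), 906--931.

\bibitem{Frank} R.~L. Frank, \emph{Sharp inequalities for coherent states and their optimizers}, Adv. Nonlinear Stud. 23 (2023).

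\bibitem{GP} B. Gustafsson and M. Putinar, \emph{The exponential transform: a renormalized Riesz potential at critical exponent}, Indiana Univ. Math. J. 52 (2003), 527--568.

\bibitem{Kalaj} D. Kalaj, \emph{The Gromov--Ros conjecture for rank-one symmetric spaces of noncompact type}, arXiv:2607.20055.

\bibitem{Kulikov} A. Kulikov, \emph{Functionals with extrema at reproducing kernels}, Geom. Funct. Anal. 32 (2022), 938--949.

\bibitem{LL} E.~H. Lieb and M. Loss, \emph{Analysis}, 2nd ed., American Mathematical Society, 2001.

\bibitem{NT} F. Nicola and P. Tilli, \emph{The Faber--Krahn inequality for the short-time Fourier transform}, Invent. Math. 230 (2022), 1--30.

\bibitem{Pommerenke} Ch. Pommerenke, \emph{\"Uber die analytische Kapazit\"at}, Arch. Math. 11 (1960), 270--277.

\bibitem{RT} J.~P.~G. Ramos and P. Tilli, \emph{A Faber--Krahn inequality for wavelet transforms}, Bull. Lond. Math. Soc. 55 (2023); arXiv:2205.07998.

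\bibitem{Remez} E.~J. Remez, \emph{Sur une propri\'et\'e des polyn\^omes de Tchebycheff}, Comm. Inst. Sci. Kharkow 13 (1936), 93--95.

\bibitem{SDW} F.~J. Simons, F.~A. Dahlen and M.~A. Wieczorek, \emph{Spatiospectral concentration on a sphere}, SIAM Rev. 48 (2006), 504--536.

\bibitem{Slepian} D. Slepian, \emph{Prolate spheroidal wave functions, Fourier analysis and uncertainty IV}, Bell System Tech. J. 43 (1964), 3009--3057.

\bibitem{SH} M. Speckbacher and T. Hrycak, \emph{Concentration estimates for band-limited spherical harmonics expansions via the large sieve principle}, J. Fourier Anal. Appl. 26 (2020).

\bibitem{TY} S. Tikhonov and P. Yuditskii, \emph{Sharp Remez inequality}, Constr. Approx. 52 (2020), 233--246.

\bibitem{Zelent} D. Zelent, \emph{Stability of concentration in the Paley--Wiener space}, arXiv:2610.01299.

\end{thebibliography}

\end{document}
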